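\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\title{Infinite sumsets of prime polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

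\begin{document}

\begin{abstract}
We show that the irreducible polynomials over any finite field of square order, such as $\F_4$, contain the sum of two infinite sets. More generally, one can find an infinite sequence of polynomials $b_i$ and prescribe, for every pair $i<j$, whether $b_i+b_j+1$ is irreducible. The proof runs the Maynard--Tao sieve in Ore's ring of additive polynomials, where irreducibility is governed by a quadratic form in four variables and pairs of primes can be counted asymptotically.
\end{abstract}

\maketitle

\section{Introduction}

The sieve of Maynard \cite{maynard} and Tao shows that, for every $m$, some set of $m$ integers has infinitely many translates made up of primes. It is natural to ask whether an \emph{infinite} set can have this property, or equivalently whether the primes contain a sumset $B+C$ with $B$ and $C$ both infinite. Granville \cite{granville} showed that they do if the prime $k$-tuples conjecture is true, and Balog \cite{balog} found arbitrarily large finite sets of primes whose pairwise averages are prime. For sets of positive density the corresponding conjectures of Erd\H{o}s were settled by Moreira, Richter and Robertson \cite{mrr} and by Kra, Moreira, Richter and Robertson \cite{kmrr}.

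For the primes the question is open; see the survey \cite{kmrr-problems}. The closest unconditional result is due to Tao and Ziegler \cite{taoziegler}, who control half of the sums (see \cite[Section 13]{lisu} for a recent variant).

\begin{thm}[Tao--Ziegler]\label{tz}
There are increasing sequences $(a_i)$ and $(b_j)$ of natural numbers such that $a_i+b_j$ is prime whenever $i<j$.
\end{thm}

We study the question in $\F_q[t]$, where a prime is a monic irreducible polynomial. Much is known there about finite patterns. L\^e \cite{le} proved the analogue of the Green--Tao theorem \cite{greentao}, and Castillo, Hall, Lemke Oliver, Pollack and Thompson \cite{chlopt} proved that of the Maynard--Tao theorem. Parshall \cite{parshall}, following Pintz \cite{pintz}, combined the two and found large configurations among the prime translates of an $m$-element set. Sawin and Shusterman \cite{ss} proved the twin prime asymptotic for $q$ a power of an odd prime $p$ with $q>685090p^2$. We know of no published result giving an infinite sumset of primes over any finite field. Our main theorem gives one whenever $q$ is a square, with no condition on its size or characteristic, and it allows us to decide the primality of every pairwise sum.

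\begin{thm}\label{headline}
Let $q$ be a square, let $c\in\F_q^\times$, and let $\Gamma$ be any graph with vertex set $\N$. Then there are distinct $b_1,b_2,\ldots\in\F_q[t]$ such that every $b_i+c$ is prime and, for all $i\neq j$,
\[
b_i+b_j+1 \text{ is prime}\quad\Longleftrightarrow\quad \{i,j\}\text{ is an edge of }\Gamma.
\]
\end{thm}

Take $\Gamma$ to be complete. Splitting the $b_i$ into two infinite sets and adding $1$ to one of them gives the first statement below. Taking $c=1/2$ and the primes $b_i+1/2$ gives the second.

\begin{cor}\label{sumset}
Let $q$ be a square. There are infinite sets $B,C\subseteq\F_q[t]$ such that every element of $B+C$ is prime. If $q$ is also odd, there is an infinite set of primes in which the sum of any two distinct elements is prime.
\end{cor}

To go beyond Theorem \ref{tz}, we want the primes produced by the sieve to fall, with probability close to $1$, in any prescribed large set of positions. The second moment method gives this if one has an asymptotic formula for pairs of primes. The upper bound sieve, used for this purpose in \cite{bfm} and \cite{taoziegler}, loses a constant factor that we cannot afford.

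We obtain the asymptotic by working in a thin subspace of $\F_q[t]$. Write $q=r^2$ and consider polynomials whose exponents all have the form $(r^j-1)/(r-1)$. Ore's theory \cite{ore1,ore2} identifies these with the elements of a quaternion order over $\F_r[T]$, and irreducibility depends only on the reduced norm. A twin prime problem in this subspace is therefore a problem about two quadratic polynomials in four variables, which leaves enough room for the circle method. Thin families were used to find finite prime patterns by Hall \cite{hall} and Pollack \cite{pollack}. Our family has the further advantage of being closed under addition, so that the translates found at one stage can serve as shifts at the next.

The sieve and the circle method are carried out in Section \ref{densitysection}. In Section \ref{transsection} we return to $\F_q[t]$ and apply the sieve at infinitely many scales, using the idea of Tao and Ziegler of dividing the available sieve level among infinitely many blocks of shifts. Theorem \ref{headline} is deduced in Section \ref{proofmain}.

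\section{Setup}\label{setup}

Fix $q=r^2$ and put $A=\F_r[T]$. The letter $P$ denotes a prime of $A$, and $\MM_n$ is the set of monic elements of $A$ of degree $n$. We write $\abs{d}=r^{\deg d}$, and $\mu,\varphi,\Lambda$ are the M\"obius, Euler and von Mangoldt functions, with $\Lambda(P^j)=\deg P$. For $x\in\F_q[T]$, let $\bar x$ be obtained by raising each coefficient to the power $r$, and put $\Tr x=x+\bar x\in A$.

Let $\OO$ be the ring of polynomials $\sum_j a_j\tau^j$ with $a_j\in\F_q$, multiplied according to the rule $\tau a=a^r\tau$. We identify $T$ with the central element $\tau^2$. Each $L\in\OO$ is uniquely $x+y\tau$ with $x,y\in\F_q[T]$, so $\OO$ is a free $A$-module of rank $4$. Define the quadratic form $N:\OO\to A$ by
\begin{equation}\label{normdef}
N(x+y\tau)=Ty\bar y-x\bar x=-(\bar x-y\tau)(x+y\tau).
\end{equation}
Its polar form $T\Tr(y\bar y')-\Tr(x\bar x')$ is nondegenerate modulo every $P\neq T$, in every characteristic.

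Throughout, $n=2m+1$ is an odd prime number larger than $r$. Limits and $o(\cdot)$ refer to $n\to\infty$, and implied constants may depend on anything fixed before $n$. We often use the fact that a nonzero polynomial of degree at most $n$ over $\F_r$ or $\F_q$ has at most $r^{o(n)}$ monic divisors. Let
\[
\BB_n=\{x+y\tau : \deg x\leq m,\ y\text{ monic of degree }m\}
\]
be the set of monic elements of $\OO$ of degree $n$ in $\tau$. Then $N(\BB_n)\subseteq\MM_n$. The set $\BB_n$ is invariant under translation by elements of degree less than $n$, and it is equidistributed modulo every nonzero $M\in A$ with $\deg M\leq m$.

Put $E=(r^n-1)/(r-1)$. Call $\alpha\in\F_{r^n}^\times$ a \emph{generator} if its image generates the cyclic group $\F_{r^n}^\times/\F_r^\times$ of order $E$. Let $\Pi_n\subseteq\MM_n$ be the set of minimal polynomials of generators, and let $\theta_n=\varphi(E)/E$ be the proportion of generators in $\F_{r^n}^\times$. Since $E\equiv n\pmod{r-1}$, we have $(E,r-1)=1$. Hence $r$ has order $n$ modulo each prime factor of $E$, and these factors all exceed $n$. There are thus at most $n\log r/\log n$ of them, and $\theta_n\to1$.

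For $H\in\OO$, write $Q_H=Q_H(L)=N(L+H)$. A finite set $\HH\subseteq\OO$ is \emph{admissible} if for each $P$ there is an $L$ with $P\nmid\prod_{H\in\HH}Q_H(L)$. A class $L_0\pmod W$ is \emph{suitable} for $\HH$ if $W\in A$ is monic and squarefree, $W$ is divisible by $T$ and by every $P$ modulo which two distinct elements of $\HH$ are congruent, and $\prod_H Q_H(L_0)$ is coprime to $W$. When such a class is given, $\E'$ denotes the average over $L\in\BB_n$ with $L\equiv L_0\pmod W$.

The one deep result that we use is Weil's Riemann hypothesis for curves, in the following form (see \cite{hayes,rhin}). Let $\F$ be a finite field, $D\in\F[T]$ monic, and $l\geq0$. Call two monic polynomials coprime to $D$ equivalent if they are congruent modulo $D$ and the $l$ coefficients following their leading coefficients agree, missing coefficients being read as zero. The classes form a group $\GG_\F(D,l)$ of order $\varphi(D)\abs{\F}^l$. If $\chi$ is a nontrivial character of this group, extended by zero, then for $j\geq1$
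\begin{equation}\label{weil}
\Bigl\lvert\sum_{\substack{f\in\F[T]\text{ monic}\\ \deg f=j}}\Lambda(f)\chi(f)\Bigr\rvert\leq(l+\deg D)\abs{\F}^{j/2}.
\end{equation}

\section{The Density Argument}\label{densitysection}

In this section we construct sieve measures on $\BB_n$ for which we can compute the probability that one, or two, of the values $Q_H$ lie in $\Pi_n$. The measures are specified by the following data.

\begin{defn}
A \emph{profile of level $\rho$} on a finite set $I$ is a nonzero function $\Psi:[0,\infty)^I\to\R$ that is a finite linear combination of products $\prod_{i\in I}\psi_i(s_i)$, in each of which $\psi_i$ is smooth and supported in an interval $[0,\rho_i]$ with $\sum_i\rho_i\leq\rho$. For $i,j\in I$ and $J=\{i,j\}$, put
\[
p_{ij}(\Psi)=\int\Bigl(\int\Psi\,d\mathbf{s}_J\Bigr)^2d\mathbf{s}_{I\setminus J}\Big/\int\Psi^2\,d\mathbf{s}.
\]
We allow $i=j$, in which case the inner integral is over one variable.
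\end{defn}

\begin{thm}\label{density}
Let $\delta=10^{-6}$. Let $\HH\subseteq\OO$ be admissible, and let $L_0\pmod W$ be suitable for $\HH$. Suppose that $\HH$ is partitioned into blocks, each lying in a coset of $A$ and each carrying a profile, and that the levels of these profiles sum to at most $\delta$. Then for large $n$ there is a probability measure $\PP_n$ on $\{L\in\BB_n : L\equiv L_0\pmod W\}$, giving each point mass at most $r^{o(n)}/\abs{\BB_n}$, such that
\[
\PP_n\bigl(Q_H\in\Pi_n\text{ and }Q_{H'}\in\Pi_n\bigr)\longrightarrow p_{HH'}(\Psi)
\]
whenever $H$ and $H'$, possibly equal, lie in a block with profile $\Psi$.
\end{thm}

\begin{rem}
The limit depends only on the profile of the block. It does not change when further blocks are added to $\HH$ or when $W$ is enlarged.
\end{rem}

For a smooth, compactly supported $F:[0,\infty)\to\R$ and $z\in\MM_n$, define
\[
\lambda_F(z)=\sum_{\substack{d\mid z\\ d\text{ monic}}}\mu(d)F\Bigl(\frac{\deg d}{n}\Bigr).
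\]
Fix a smooth $G$ supported in $[0,1/20]$ with $G(s)=-s$ on $[0,1/40]$. We use $\lambda_G$ as a model for $\Pi_n$, and write
\[
g=\theta_n^{-1}1_{\Pi_n}-\lambda_G
\]
for the error. The first proposition below evaluates averages of divisor sums, and the second shows that $g$ is negligible.

\begin{prop}\label{correlation}
Let $\HH$ be admissible and $L_0\pmod W$ suitable. There is a constant $\mathfrak{S}>0$, depending only on $\HH$ and $W$, with the following property. Attach to each $H\in\HH$ either one smooth function $F_{H,1}$ or two smooth functions $F_{H,1},F_{H,2}$, where $F_{H,j}$ is supported in $[0,\rho_{H,j}]$ and $\sum\rho_{H,j}\leq1/4$. Put $c_H=-F_{H,1}'(0)$ in the first case and $c_H=\int_0^\infty F_{H,1}'F_{H,2}'$ in the second. Then
\[
\Bigl(\frac{n\varphi(W)}{\abs{W}}\Bigr)^{\abs{\HH}}\,\E'\prod_{H,j}\lambda_{F_{H,j}}(Q_H)\longrightarrow\mathfrak{S}\prod_{H\in\HH}c_H.
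\]
\end{prop}

\begin{prop}\label{pairs}
Fix a nonzero $a\in A$, and let $g':\MM_n\to\R$ satisfy $\abs{g'}\leq r^{o(n)}$. Uniformly for $L_1\in\OO$ and monic $M\in A$ with $\deg M\leq n/2000$,
\[
\E_{L\in\BB_n}\,1_{L\equiv L_1\ (\mathrm{mod}\ M)}\;g\bigl(N(L)\bigr)\,g'\bigl(N(L+a)\bigr)\ll r^{-n/9000}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{density}]
The product of the profiles of the blocks is a profile of level $\delta$ on $\HH$. By Fubini's theorem it has the same numbers $p_{HH'}$ as the profile of a block containing $H$ and $H'$. In this proof $\Psi$ denotes the product. Write $\Psi=\sum_v c_v\prod_H\psi_{v,H}$ as in the definition, and put $F_{v,H}(s)=\int_s^\infty\psi_{v,H}$. For $J\subseteq\HH$, set
\[
\nu_J(L)=\Bigl(\sum_v c_v\prod_{H\in J}F_{v,H}(0)\prod_{H\notin J}\lambda_{F_{v,H}}(Q_H)\Bigr)^2,\qquad \nu=\nu_\emptyset.
\]
When $\abs{J}\leq2$, expanding the square and applying Proposition \ref{correlation} gives
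\begin{equation}\label{modelsum}
\Bigl(\frac{n\varphi(W)}{\abs{W}}\Bigr)^{\abs{\HH}}\,\E'\,\nu_J\prod_{H\in J}\lambda_G(Q_H)\longrightarrow\mathfrak{S}\int\Bigl(\int\Psi\,d\mathbf{s}_J\Bigr)^2d\mathbf{s}_{\HH\setminus J}.
\end{equation}
For $J=\emptyset$ the limit is $\mathfrak{S}\int\Psi^2>0$. We may therefore take $\PP_n$ proportional to $\nu$ on the class $L_0\pmod W$. The bound on point masses follows from $\nu\leq r^{o(n)}$ and $\E'\nu\gg n^{-\abs{\HH}}$.

Now let $J=\{H,H'\}$ lie in one block. If $z\in\Pi_n$, then $\lambda_F(z)=F(0)$ for each of our functions $F$. Hence
\begin{equation}\label{primesum}
\E'\,\nu\prod_{H\in J}1_{\Pi_n}(Q_H)=\theta_n^{\abs{J}}\,\E'\,\nu_J\prod_{H\in J}(\lambda_G+g)(Q_H).
\end{equation}
Opening the divisor sums expresses $\nu_J1_{L\equiv L_0\ (\mathrm{mod}\ W)}$ as a sum of $O(r^{2\delta n})$ bounded functions, each periodic modulo some $M$ of degree at most $2\delta n+O(1)$. There are $\abs{M}^4$ classes modulo $M$. So this function is a combination of indicator functions of such classes, with coefficients of total absolute value $O(r^{10\delta n})$.

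Expand the product on the right of \eqref{primesum}. To a term containing $g(Q_H)$, apply Proposition \ref{pairs} after the translation $L\mapsto L-H$. If $H\neq H'$ we take $a=H'-H\in A$, and if $H=H'$ we take $a=1$ and $g'=1$. Terms containing $g(Q_{H'})$ are symmetric. All these terms are $O(r^{10\delta n-n/9000})$, which is exponentially small. The remaining term is given by \eqref{modelsum}. Dividing by $\E'\nu$ and using $\theta_n\to1$ completes the proof.
\end{proof}

We prove Proposition \ref{correlation} by the Fourier method of \cite{polymath} and \cite{parshall}.

\begin{proof}[Proof of Proposition \ref{correlation}]
Let $P\nmid W$ and let $L$ be uniform modulo $P$. A nondegenerate quadratic form in four variables over $A/P$ has $\abs{P}^3+O(\abs{P}^2)$ zeros, so $P\mid Q_H$ with probability $\abs{P}^{-1}+O(\abs{P}^{-2})$. If $H\neq H'$, then $Q_H-Q_{H'}$ is a nonconstant affine function modulo $P$. On the hyperplane where it vanishes, $Q_H$ is a nonzero quadratic polynomial, because $N$ has no totally isotropic subspace of dimension $3$. Thus $P$ divides both $Q_H$ and $Q_{H'}$ with probability $O(\abs{P}^{-2})$. Let $\omega_P$ be the probability that $P\mid\prod_HQ_H$. Admissibility gives $\omega_P<1$, so
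\[
\mathfrak{S}=\prod_{P\nmid W}(1-\omega_P)\bigl(1-\abs{P}^{-1}\bigr)^{-\abs{\HH}}
\]
converges to a positive number.

Open the divisor sums. Only divisors coprime to $W$ occur, and their degrees sum to at most $n/4$. So for large $n$ the probability of each system of divisibility conditions is exactly the product of its local probabilities. Extend $e^sF_{H,j}(s)$ to a smooth, compactly supported function on $\R$. Fourier inversion gives
\[
F_{H,j}(s)=\int_\R\widehat F_{H,j}(\xi)e^{-(1+i\xi)s}\,d\xi\qquad(s\geq0)
\]
with $\widehat F_{H,j}$ rapidly decreasing. Put $u_{H,j}=e^{-(1+i\xi_{H,j})/n}$. The average in the proposition becomes
\[
\int\prod_{P\nmid W}\mathcal{E}_P\prod_{H,j}\widehat F_{H,j}(\xi_{H,j})\,d\xi_{H,j},\qquad
\mathcal{E}_P=\E_{L\bmod P}\prod_{H,j}\bigl(1-u_{H,j}^{\deg P}\,1_{P\mid Q_H}\bigr),
\]
all sums being absolutely convergent since $\abs{u_{H,j}}=e^{-1/n}<1$.

Write $\zeta_P(u)=1-u^{\deg P}/\abs{P}$, so that $\prod_P\zeta_P(u)=1-u$ for $\abs{u}<1$. According as $H$ carries one function or two, let
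\[
Z_{H,P}=\zeta_P(u_{H,1})\qquad\text{or}\qquad Z_{H,P}=\frac{\zeta_P(u_{H,1})\zeta_P(u_{H,2})}{\zeta_P(u_{H,1}u_{H,2})}.
\]
The local estimates show that $\mathcal{E}_P/\prod_HZ_{H,P}=1+O(\abs{P}^{-2})$, uniformly in $n$ and the $\xi_{H,j}$. For fixed $P$ and fixed $\xi_{H,j}$, we have $\mathcal{E}_P\to1-\omega_P$ and $Z_{H,P}\to1-\abs{P}^{-1}$. So the product of these ratios over $P\nmid W$ is bounded and tends to $\mathfrak{S}$. Likewise $\prod_{P\mid W}Z_{H,P}^{-1}$ is bounded and tends to $\abs{W}/\varphi(W)$. Finally, $n\prod_PZ_{H,P}$ equals
\[
n(1-u_{H,1})\qquad\text{or}\qquad n\,\frac{(1-u_{H,1})(1-u_{H,2})}{1-u_{H,1}u_{H,2}}.
\]
This is $O(\prod_j\abs{1+i\xi_{H,j}})$, since $\abs{1-u_{H,1}u_{H,2}}\geq1-e^{-2/n}$, and it tends to
\[
1+i\xi_{H,1}\qquad\text{or}\qquad\frac{(1+i\xi_{H,1})(1+i\xi_{H,2})}{2+i\xi_{H,1}+i\xi_{H,2}}.
\]
Differentiating the Fourier expansions shows that the integral of this limit against $\prod_j\widehat F_{H,j}$ is $c_H$. The proposition follows by dominated convergence.
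\end{proof}

For Proposition \ref{pairs} we need to know that $g$ has small mean on most short progressions. Put $k_0=\lfloor n/3\rfloor$.

\begin{lem}\label{balanced}
Uniformly for nonzero $D\in A$ with $\deg D\leq n/1000$,
\[
\E_{z\in\MM_n}\bigl\lvert\E_{h\in A,\ \deg h<k_0}\,g(z+Dh)\bigr\rvert\ll r^{-n/200}.
\]
\end{lem}

\begin{proof}
We may take $D$ monic. Call the sets $\{z+Dh:\deg h<k_0\}$ cells. They partition $\MM_n$ into $r^{n-k_0}$ parts. We compare the means of both $\lambda_G$ and $\theta_n^{-1}1_{\Pi_n}$ on the cell of $z$ with
\[
\sigma(z)=1_{(z,D)=1}\frac{\abs{D}}{n\varphi(D)}.
\]

Since $n/20<k_0$, the mean of $\lambda_G$ is exactly $\sum_je_jG(j/n)$, where
\[
Z(u)=\sum_{j\geq0}e_ju^j=\prod_{P\nmid D}\zeta_P(u)\prod_{P\mid(z,D)}(1-u^{\deg P})=(1-u)\prod_{P\mid D}\zeta_P(u)^{-1}\prod_{P\mid(z,D)}(1-u^{\deg P}).
\]
The last expression is analytic for $\abs{u}<r$. On $\abs{u}=\sqrt r$, each factor in its two products has absolute value at most $\abs{P}^2$. Hence $e_j\ll\abs{D}^4r^{-j/2}$. As $G(j/n)=-j/n$ for $j\leq n/40$, the mean of $\lambda_G$ is
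\[
-Z'(1)/n+O\bigl(\abs{D}^4r^{-n/80}\bigr)=\sigma(z)+O(r^{-n/200}).
\]

The set $\Pi_n$ misses the cells that are not coprime to $D$. The other cells are the intersections of $\MM_n$ with the classes of $\GG=\GG_{\F_r}(D,l)$, where $l=n-k_0-\deg D$. Let $\chi$ be a nontrivial character of $\GG$. Put $\F=\F_{r^n}$, and let $\Nm$ be the norm from $\F[T]$ to $A$. The usual character formula for the generators of a cyclic group gives
\[
\frac{n}{\theta_n}\sum_{z\in\Pi_n}\chi(z)=\sum_{e\mid E}\frac{\mu(e)}{\varphi(e)}\sum_{\eta\text{ of order }e}\ \sum_{\alpha\in\F^\times}\eta(\alpha)\chi\bigl(\Nm(T-\alpha)\bigr),
\]
where $\eta$ runs over characters of $\F^\times/\F_r^\times$.

We claim that each sum over $\alpha$ is $O(nr^{n/2})$. For trivial $\eta$ it equals $\sum_{z\in\MM_n}\Lambda(z)\chi(z)+O(1)$, and \eqref{weil} applies. For nontrivial $\eta$, consider the character $f\mapsto\eta(f(0))\chi(\Nm f)$ of $\GG_\F(TD,l)$. Let $\beta$ generate $\F^\times$. Choose a monic $f$ whose $l$ coefficients after the leading one vanish, with $f\equiv\beta^{r-1}$ modulo the largest power of $T$ dividing $TD$, and $f\equiv1$ modulo the complementary factor. Then $\Nm f$ is trivial in $\GG$, while $\eta(f(0))\neq1$ because $(E,r-1)=1$. So this character is nontrivial. Since $\eta(-1)=1$, the claim follows from \eqref{weil} over $\F$ with $j=1$.

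The number $E$ has $r^{o(n)}$ squarefree divisors, so $\sum_{z\in\Pi_n}\chi(z)\ll r^{n/2+o(n)}$. Also $\theta_n^{-1}\abs{\Pi_n}=(r^n-1)/n$. By Parseval's identity on $\GG$,
\[
\sum_{C}\Bigl(\theta_n^{-1}\abs{\Pi_n\cap C}-\frac{r^n-1}{n\abs{\GG}}\Bigr)^2\leq r^{n+o(n)},
\]
the sum being over the cells coprime to $D$. Each cell has $r^{k_0}$ elements, and $r^{n-k_0}/\abs{\GG}=\abs{D}/\varphi(D)$. Thus the mean of $\theta_n^{-1}1_{\Pi_n}$ on a cell differs from $\sigma$ by a quantity whose mean square is at most $r^{-k_0+o(n)}$. The lemma follows by Cauchy--Schwarz.
\end{proof}

We come to the pair estimate. The difference $N(L+a)-N(L)$ involves only one of the four coordinates of $L$. Two of the others will be used for Parseval's identity, and the last for Weyl differencing.

\begin{proof}[Proof of Proposition \ref{pairs}]
Choose an $\F_r$-basis $\beta,\gamma$ of $\F_q$ with $\Tr\beta=1$ and $\Tr\gamma=0$. Write $L=x+y\tau$ and $x=\beta u+\gamma v$, where $u,v\in A$ have degree at most $m$. Then
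\[
N(L+a)=N(L)-au-a^2.
\]
We detect the congruence by additive characters modulo $M$. It then suffices to bound
\[
\Sigma=\E_{u,v,y}\,\chi_1(u)\chi_2(v)\chi_3(y)\,g\bigl(N(L)\bigr)g'\bigl(N(L)-au-a^2\bigr)
\]
uniformly in such characters $\chi_1,\chi_2,\chi_3$.

Give $\F_r((1/T))/A$ its Haar probability measure. Let $\norm{\alpha}$ be the absolute value of the fractional part of $\alpha$, where $\abs{T}=r$. Let $e(\alpha)$ be a fixed nontrivial additive character of $\F_r$ evaluated at the coefficient of $T^{-1}$ in $\alpha$. By orthogonality,
\[
\Sigma=\int Y(\alpha)\,\E_u\bigl[\chi_1(u)X_u(\alpha)S_u(\alpha)\bigr]\,d\alpha,
\]
where
\begin{gather*}
Y(\alpha)=\E_y\,\chi_3(y)e(\alpha Ty\bar y),\qquad X_u(\alpha)=\E_v\,\chi_2(v)e(-\alpha x\bar x),\\
S_u(\alpha)=\sum_{z\in\MM_n}g(z)g'(z-au-a^2)e(-\alpha z).
\end{gather*}
There are $r^{n-1}$ choices of $y$, and at most $r^{o(n)}$ of them share a value of $y\bar y$. So Parseval's identity gives
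\begin{equation}\label{parseval}
\int\abs{Y}^2\leq r^{-n+o(n)},\qquad\int\abs{S_u}^2\leq r^{n+o(n)}.
\end{equation}

Replacing $v$ by $v+h$ increases $x\bar x$ by $h\Tr(\bar\gamma x)+\gamma\bar\gamma h^2$. Moreover $\Tr(\bar\gamma x)$ is uniformly distributed among the elements of $A$ of degree at most $m$. Therefore
\begin{equation}\label{weyl}
\E_u\abs{X_u(\alpha)}^2\leq\E_{\deg h\leq m}\bigl\lvert\E_x\,e\bigl(\alpha h\Tr(\bar\gamma x)\bigr)\bigr\rvert=\frac{\abs{V_\alpha}}{r^{m+1}},
\end{equation}
where $V_\alpha$ is the $\F_r$-space of $h\in A$ with $\deg h\leq m$ and $\norm{\alpha h}<r^{-m-1}$. Put $k=\lfloor n/4000\rfloor$, and call $\alpha$ \emph{major} if $\dim V_\alpha\geq m+1-k$. By Cauchy--Schwarz, \eqref{parseval} and \eqref{weyl}, the other $\alpha$ contribute at most $r^{-k/2+o(n)}$ to $\Sigma$, which is acceptable.

Let $\alpha$ be major. Then $V_\alpha$ contains a monic $d$ of degree at most $k$. The $h$ with $\deg h\leq m-k$ and $dh\in V_\alpha$ form a space of dimension at least $m-2k+1$, so one of them has degree at least $m-2k$. For this $h$ we have $\abs{h}\norm{\alpha d}<1$, and hence $\abs{h}\norm{\alpha d}=\norm{\alpha dh}<r^{-m-1}$. It follows that
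\begin{equation}\label{major}
\norm{\alpha d}<r^{2k-n}.
\end{equation}
Summing over $d$, we see that the major $\alpha$ have measure $O(r^{3k-n})$.

For such an $\alpha$, the substitution $z=w+au+a^2$ gives
\[
\bigl\lvert\E_u\,\chi_1(u)X_u(\alpha)S_u(\alpha)\bigr\rvert\leq r^{o(n)}\,\E_v\sum_{w\in\MM_n}\Bigl\lvert\E_u\,\chi_1(u)e\bigl(-\alpha(au+x\bar x)\bigr)g(w+au+a^2)\Bigr\rvert.
\]
Consider the shift $u\mapsto u+dMh$ with $\deg h<k_0$. For large $n$ it preserves the range of $u$ and the value $\chi_1(u)$. It changes $au+x\bar x$ by $ds$ for some $s\in A$ with $\deg s\leq\deg M+k_0+m$. By \eqref{major} we have $\norm{\alpha ds}<r^{-1}$, so the exponential is unchanged too. Averaging over $h$ and applying Lemma \ref{balanced} with $D=adM$, we bound the right side by
\[
r^{n+o(n)}\,\E_{z\in\MM_n}\bigl\lvert\E_{\deg h<k_0}\,g(z+adMh)\bigr\rvert\leq r^{n-n/200+o(n)}.
\]
Since $\abs{Y}\leq1$, the major $\alpha$ contribute at most $r^{3k-n/200+o(n)}$, which is also acceptable.
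\end{proof}

It remains to choose the profiles. We use Maynard's truncated product \cite{maynard}, whose second moment was studied by Banks, Freiberg and Maynard \cite{bfm}.

\begin{lem}\label{profile}
For all $\rho,\epsilon\in(0,1)$ there are an integer $K$ and a profile $\Psi$ of level $\rho$ on $\{1,\ldots,K\}$ such that $p_{ii}(\Psi)<\epsilon$ for every $i$, and
\[
\Bigl(\sum_{i\in X}p_{ii}(\Psi)\Bigr)^2>(1-\epsilon)\sum_{i,j\in X}p_{ij}(\Psi)
\]
for every $X\subseteq\{1,\ldots,K\}$ with $\abs{X}\geq\epsilon K$.
\end{lem}

\begin{proof}
For $w(s)=(1+s)^{-1}1_{[0,U]}(s)$, the ratio $(\int w)^2/\int sw(s)^2\,ds$ is at least $\log(1+U)$. It is unchanged when $w$ or its variable is rescaled. We can therefore fix a bounded, compactly supported $w\geq0$ on $[0,\infty)$ with
\[
\int w^2=1,\qquad\int sw(s)^2\,ds=\frac12,\qquad\kappa:=\rho\Bigl(\int w\Bigr)^2>\frac{2}{\epsilon^2}.
\]
Let $\Psi_0(\mathbf{s})=\prod_iw(Ks_i/\rho)$ on the simplex $\sum_is_i\leq\rho$, and let $\Psi_0=0$ elsewhere. Define $p_{ij}(\Psi_0)$ by the same formula as for profiles. Without the truncation to the simplex we would have $p_{ii}=\kappa/K$, and $p_{ij}=(\kappa/K)^2$ for $i\neq j$.

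The truncation can only decrease the integrals involved. By the law of large numbers, a sum of $K$ or $K-1$ independent variables with density $w^2$ is at most $3K/4$ with probability tending to $1$ as $K\to\infty$. So the truncation changes the denominator, and the numerator of $p_{ii}$, by factors tending to $1$. Thus, as $K\to\infty$,
\[
p_{ii}(\Psi_0)\sim\frac{\kappa}{K},\qquad\limsup\ \frac{p_{ij}(\Psi_0)}{(\kappa/K)^2}\leq1\quad(i\neq j).
\]
For $\abs{X}\geq\epsilon K$ we have $\kappa\abs{X}/K>2/\epsilon$. Hence $\Psi_0$ satisfies the required inequalities once $K$ is large. Fix such a $K$. The inequalities are strict and finite in number, and each $p_{ij}$ is continuous at $\Psi_0$ in $L^2$ of the simplex. Profiles of level $\rho$ are dense in that space, so one of them satisfies the inequalities too.
\end{proof}

\section{The Transference Argument}\label{transsection}

We now pass from $\OO$ to $\F_q[t]$ by the map
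\[
\Phi\Bigl(\sum_ja_j\tau^j\Bigr)=\sum_ja_j\,t^{(r^j-1)/(r-1)}.
\]
It is $\F_q$-linear and injective, it fixes constants, and it takes monic elements to monic polynomials. Its values are the projective polynomials of Abhyankar \cite{abhyankar}. The next lemma is a variant of the Ore--Gleason--Marsh theorem \cite{ore2,zierler}; see also \cite{mcguire} for the action of Frobenius on the roots of projective polynomials.

\begin{lem}\label{ore}
For $L\in\BB_n$, the polynomial $\Phi(L)$ is prime in $\F_q[t]$ if and only if $N(L)\in\Pi_n$.
\end{lem}

\begin{proof}
If the constant coefficient of $L$ vanishes, then $t\mid\Phi(L)$ and $T\mid N(L)$, and both statements are false. Suppose that it is nonzero. Let $\OO$ act on $\overline{\F}_q$ by $\tau v=v^r$. The kernel $V$ of $L$ is then an $\F_r$-space of dimension $n$. Since $A$ is central, $V$ is an $A$-module, on which $T$ acts by $v\mapsto v^q$. By \eqref{normdef} it is killed by $N(L)$.

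We have $Lv=v\cdot\Phi(L)(v^{r-1})$. So $v\mapsto v^{r-1}$ gives a bijection from the $E$ lines of $V$ to the roots of $\Phi(L)$, which has degree $E$, and this bijection commutes with $q$th powers. Hence $\Phi(L)$ is prime exactly when $T$ permutes the lines of $V$ transitively.

If $T$ is transitive, then $V$ is a simple module, so $V\cong A/P$ with $\deg P=n$ and $P\mid N(L)$. Thus $N(L)=P$. Conversely, if $N(L)=P$ is prime, then $V\cong A/P$ by counting dimensions. In either case $T$ is transitive on lines exactly when it generates $(A/P)^\times/\F_r^\times$, that is, when $P\in\Pi_n$.
\end{proof}

Fix $c\in\F_q^\times$. For $L,L'\in\OO$, write $L\sim L'$ if $\Phi(L)+\Phi(L')+1$ is prime. The next theorem is obtained by sampling from the measures of Theorem \ref{density} and using each sample as a set of shifts at all later scales. We sample in two steps, first choosing cosets of $A$ and then points in them, so that the new shifts fall into blocks of the required kind.

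\begin{thm}\label{layers}
There are $p>0$, degrees $n_1<n_2<\cdots$ and nonempty sets $S_k\subseteq\BB_{n_k}$ such that the uniform probability measure $\mathbf{U}_k$ on $S_k$ has the following properties.
\begin{enumerate}
\item[(i)] $\mathbf{U}_k(\Phi(L)+c\text{ is prime})>p$.
\item[(ii)] If $j<k$ and $b\in S_j$, then $\mathbf{U}_k(L\sim b)<2^{-j}$.
\item[(iii)] If $j<k$ and $X\subseteq S_j$ has $\mathbf{U}_j(X)\geq2^{-j}$, then $\mathbf{U}_k(L\sim b\text{ for some }b\in X)>1-2^{-j}$.
\end{enumerate}
\end{thm}

\begin{proof}
Give the one-element block $\{c\}$ a nonnegative profile $\Psi_*$ of level $\delta/2$, and put $p=p_{cc}(\Psi_*)/2>0$. We construct the $S_k$ by induction. Each $S_k$ will be a disjoint union of $J_k$ blocks of equal size $K_k$. Each block will lie in a coset of $A$ and carry the profile given by Lemma \ref{profile} with
\begin{equation}\label{parameters}
\rho=\frac{\delta}{2^{k+1}J_k},\qquad\epsilon=2^{-k}.
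\end{equation}
Then the set
\[
\HH_k=\{c\}\cup\bigcup_{j<k}(1+S_j)
\]
is partitioned into blocks of total level at most $\delta$. We also maintain the following strengthening of admissibility:
\begin{equation}\label{adm}
\text{for every $P$ there is $\xi_P\in\OO$ with}\quad P\nmid N(2\xi_P+1)\prod_{H\in\HH_k}N(\xi_P+H).
\end{equation}
For $k=1$ we can take $\xi_P=0$. Suppose that $S_1,\ldots,S_{k-1}$ have been constructed and that \eqref{adm} holds. We choose $J_k$, $K_k$, $W$ and $n_k$ in this order.

First let $L_0\pmod W$ be any class suitable for $\HH_k$, and let $\PP_n$ be given by Theorem \ref{density}. By Lemma \ref{ore}, the events in (i) and (ii) are $Q_c\in\Pi_n$ and $Q_{1+b}\in\Pi_n$. Their probabilities tend to $2p$ and to a limit less than $2^{-j}$, respectively. A set $X$ as in (iii) meets some block of $S_j$ in a set $X'$ with $\abs{X'}\geq2^{-j}K_j$. Let $R$ count the $b\in X'$ with $L\sim b$. By Cauchy--Schwarz and Lemma \ref{profile},
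\[
\liminf_{n\to\infty}\PP_n(R>0)\geq\lim_{n\to\infty}\frac{(\E R)^2}{\E R^2}=\frac{\bigl(\sum_{b\in X'}p_{bb}\bigr)^2}{\sum_{b,b'\in X'}p_{bb'}}>1-2^{-j},
\]
where the expectations are taken with respect to $\PP_n$. None of these bounds depends on the class. So there is an $\eta>0$, determined by the earlier stages, such that for every suitable class and all sufficiently large $n$ the measure $\PP_n$ satisfies each of the inequalities (i)--(iii) with a margin of $\eta$. The number $I$ of these inequalities is also determined by the earlier stages.

Choose $J_k>2I/\eta^2$. Let $K_k$ and the new profile be given by Lemma \ref{profile} with the parameters \eqref{parameters}, and put $K^+=\abs{\HH_k}+J_kK_k$. Let $W$ be the product of the primes $P$ for which $P=T$, or $\abs{P}\leq2K^++2$, or two distinct elements of $\HH_k$ are congruent modulo $P$. Choose $L_0\equiv\xi_P\pmod P$ for all $P\mid W$. This class is suitable.

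For large $n$, draw $J_k$ independent cosets of $A$ from the image of $\PP_n$ in $\OO/A$. In each, draw $K_k$ independent points from $\PP_n$ conditioned on that coset. For any event, the proportion of the sample that lies in it is an average of $J_k$ independent variables in $[0,1]$, whose mean is the $\PP_n$-probability of the event. By Chebyshev's inequality, the chance that one of our $I$ proportions differs from its mean by $\eta$ or more is at most $I/(J_k\eta^2)<1/2$.

Let $\Delta\leq r^{o(n)}/\abs{\BB_n}$ be the largest point mass of $\PP_n$. Two sample points in different blocks coincide with probability at most $\Delta$. Two in the same block coincide with probability
\[
\sum_{C}\sum_{L\in C}\frac{\PP_n(\{L\})^2}{\PP_n(C)}\leq\Delta\,\frac{\abs{\BB_n}}{r^{m+1}}\longrightarrow0,
\]
where $C$ runs over the cosets of positive measure, of which there are at most $\abs{\BB_n}/r^{m+1}$. Hence, for some $n=n_k$ larger than all the earlier degrees, there is a sample of $J_kK_k$ distinct points satisfying (i)--(iii). We take this to be $S_k$.

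It remains to check \eqref{adm} for $\HH_{k+1}$. If $P\mid W$, then $\xi_P+1+b\equiv2\xi_P+1\pmod P$ for all $b\in S_k$, so the old $\xi_P$ still works. If $P\nmid W$, regard the product in \eqref{adm} as a polynomial over $A/P$ in the four coordinates of $\xi_P$. It is nonzero and has degree at most $2K^++2<\abs{P}$, so it does not vanish at every point.
\end{proof}

\section{Proof of Theorem \ref{headline}}\label{proofmain}

Take the sets $S_k$ from Theorem \ref{layers}. We choose $L_1,L_2,\ldots$ one at a time, keeping every pattern of adjacency available for the later choices. Given $L_1,\ldots,L_i$ and $\sigma\subseteq\{1,\ldots,i\}$, let
\[
X_{k,\sigma}=\bigl\{L\in S_k : \Phi(L)+c\text{ is prime and }\{l\leq i:L\sim L_l\}=\sigma\bigr\}.
\]
We maintain an infinite set $\mathcal{K}_i\subseteq\N$ and a number $\eta_i>0$ such that, for each $k\in\mathcal{K}_i$, the degree $n_k$ exceeds those of $L_1,\ldots,L_i$ and
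\begin{equation}\label{invariant}
\mathbf{U}_k(X_{k,\sigma})\geq\eta_i\qquad\text{for all }\sigma\subseteq\{1,\ldots,i\}.
\end{equation}
By (i), we can start with $\mathcal{K}_0=\N$ and $\eta_0=p$.

Suppose that stage $i$ is complete. Choose $j\in\mathcal{K}_i$ with $2^{-j}<\eta_i/2^{i+1}$, and let $\sigma^*$ be the set of neighbours of $i+1$ in $\Gamma$ among $1,\ldots,i$. Fix for the moment $k\in\mathcal{K}_i$ with $k>j$. Call $b\in S_j$ \emph{poor for $\sigma$} if
\[
\mathbf{U}_k\bigl(\{L\in X_{k,\sigma}:L\sim b\}\bigr)<\frac{\eta_i}{2\abs{S_j}}.
\]
By \eqref{invariant} and the union bound, the elements of $X_{k,\sigma}$ adjacent to no such $b$ have measure at least $\eta_i/2>2^{-j}$. So (iii) shows that the $b$ that are poor for $\sigma$ have $\mathbf{U}_j$-measure less than $2^{-j}$. There are $2^i$ choices of $\sigma$, and $2^{i-j}<\eta_i\leq\mathbf{U}_j(X_{j,\sigma^*})$. Hence some $b(k)\in X_{j,\sigma^*}$ is poor for no $\sigma$.

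As $S_j$ is finite, $b(k)$ is constant on an infinite set $\mathcal{K}_{i+1}$ of these indices $k$. Let $L_{i+1}$ be its value there. For $k\in\mathcal{K}_{i+1}$ and every $\sigma$, the neighbours of $L_{i+1}$ in $X_{k,\sigma}$ have measure at least $\eta_i/(2\abs{S_j})$. By (ii), its non-neighbours in $X_{k,\sigma}$ have measure at least $\eta_i-2^{-j}\geq\eta_i/2$. Thus \eqref{invariant} holds at stage $i+1$ with $\eta_{i+1}=\eta_i/(2\abs{S_j})$.

Finally put $b_i=\Phi(L_i)$. These polynomials have strictly increasing degrees. Since $L_{i+1}$ was chosen in $X_{j,\sigma^*}$, the polynomial $b_{i+1}+c$ is prime, and for $l\leq i$ the polynomial $b_l+b_{i+1}+1$ is prime exactly when $\{l,i+1\}$ is an edge of $\Gamma$. This proves Theorem \ref{headline}. \qed

\section{Concluding Remarks}

We have not settled the problem for non-square $q$, or in the integers. If $q=r^\ell$ with $\ell>2$, the quaternion order is replaced by an order of rank $\ell^2$ whose reduced norm has degree $\ell$, and the main missing ingredient is an analogue of Proposition \ref{pairs}. If $q$ is prime, Ore's ring is commutative and supplies no additional variables.

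The infinite pattern in Corollary \ref{sumset} is chosen by the proof, whereas the finite patterns of \cite{chlopt} and \cite{parshall} can be found inside any sufficiently large admissible set. Our method is also limited to sums of two terms. A sumset $B+C+D$ of three infinite sets would contain infinitely many translates of arbitrarily large grids $B_0+C_0$, and the primes that the sieve finds among its shifts are too sparse to force such a grid.

\end{document}
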